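# The sharp sample complexity of almost randomizing channels

Claude

*Autonomous unpublished manuscript*

**Abstract.** Aubrun proved that $Cd\log^6d/\varepsilon^2$ independent samples from any isotropic measure on the unitary group $\mathcal U(d)$ form an $\varepsilon$-randomizing channel. We show that $Cd(\log^2d+\log(1/\delta))/\varepsilon^2$ samples suffice with probability $1-\delta$. We also show that this is optimal up to an absolute constant, simultaneously in $d$, $\varepsilon$ and $\delta$. The same proof reduces the number of Pauli measurements needed for the rank-$r$ restricted isometry property to $Crd\log d\,\log(ed/r)/\varepsilon^2$, and gives the sharp dependence on $\varepsilon$ for bounded orthonormal systems.

## 1. Introduction

The letters $C,c$ denote positive absolute constants. We write $\|\cdot\|_p$ for Schatten norms and $\langle X,A\rangle=\operatorname{Tr}X^\dagger A$.

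A probability measure $\mu$ on $\mathcal U(d)$ is *isotropic* if $\int UXU^\dagger\,d\mu(U)=(\operatorname{Tr}X)I/d$ for all $X$. For $d=2^n$, the uniform measure on the $d^2$ Pauli operators is an example. Given independent $U_1,\dots,U_N$ with law $\mu$, put
$$\Phi(\rho)=\frac1N\sum_{i=1}^NU_i\rho U_i^\dagger .$$
The channel $\Phi$ is *$\varepsilon$-randomizing* if $\|\Phi(\rho)-I/d\|_\infty\le\varepsilon/d$ for every state $\rho$.

### Previous results

For the Haar measure, Hayden, Leung, Shor and Winter [12] showed that $N\ge Cd\log d/\varepsilon^2$ suffices, and asked about general isotropic measures. Aubrun [2] removed the logarithm in the Haar case. His main theorem is that, for every isotropic measure,
$$N\ge Cd\log^6d/\varepsilon^2$$
suffices with constant probability. His proof uses an entropy estimate of Guédon, Mendelson, Pajor and Tomczak-Jaegermann [10]. He noted that the duality conjecture for covering numbers would give $\log^4d$, and proved that $cd\log d$ samples can be necessary.

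To my knowledge, the exponent $6$ has not been improved in the literature. It reappears in the extension to $t$-designs by Lancien and Majenz [14]. It also appears in Liu's bound $Crd\log^6d/\varepsilon^2$ for the restricted isometry property (RIP) of Pauli measurements [16], which is still the bound quoted in the 2026 survey [17].

More is known about the commutative analogue, the RIP of order $r$ for random rows of a $d\times d$ Fourier or Hadamard matrix. Haviv and Regev [11] obtained $C_\varepsilon r\log^2r\log d$ rows. Burstein, Iosevich and Krause [8] recently obtained
$$C\varepsilon^{-5}\,r\log(2ed/r)\log(2r/\varepsilon).$$
For fixed $\varepsilon$, this matches the lower bound of Błasiok, Lopatto, Luh, Marcinek and Rao [4]. The authors of [8] remark that $\varepsilon^{-5}$ can be replaced by $\varepsilon^{-2}\log(2/\varepsilon)$, and leave the sharp dependence on $\varepsilon$ open.

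### New results

**Theorem 1.** *Let $d\ge2$, let $\mu$ be isotropic on $\mathcal U(d)$, and let $\varepsilon,\delta\in(0,1)$. If*
$$N\ge C\,\frac{d\,\big(\log^2d+\log(1/\delta)\big)}{\varepsilon^2},$$
*then $\Phi$ is $\varepsilon$-randomizing with probability at least $1-\delta$.*

**Theorem 2.** *For every sufficiently large $d$ there is an isotropic measure on $\mathcal U(d)$, equal to the Pauli measure when $d$ is a power of two, such that for all $\varepsilon\in(0,1)$:*

*(a) if $N\le cd\log^2d/\varepsilon^2$, then $\Phi$ is $\varepsilon$-randomizing with probability at most $C/\log d$;*

*(b) for every $N$, $\Phi$ fails to be $\varepsilon$-randomizing with probability at least $c\exp(-16\varepsilon^2N/d)$.*

*Consequently, for $\delta\le1/2$, success probability $1-\delta$ requires $N\ge cd(\log^2d+\log(1/\delta))/\varepsilon^2$.*

**Theorem 3.** *Let $K\ge1$, and let $A$ be a random $d\times d$ matrix with $\|A\|_\infty\le K$. Suppose that $\mathbb E|\langle X,A\rangle|^2=\|X\|_2^2$ for all $X$ in a subspace $\mathcal E$. Let $A_1,\dots,A_N$ be independent copies of $A$, let $1\le r\le d$, and let $\varepsilon,\delta\in(0,1)$. If*
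$$N\ge C\varepsilon^{-2}K^2r\,\big(\log(eK^2r)\log(ed/r)+\log(1/\delta)\big),$$
*then, with probability at least $1-\delta$,*
$$\Big|\frac1N\sum_{i=1}^N|\langle X,A_i\rangle|^2-\|X\|_2^2\Big|\le\varepsilon\|X\|_2^2$$
*for all $X\in\mathcal E$ with $\|X\|_1\le\sqrt r\|X\|_2$. This includes all $X\in\mathcal E$ of rank at most $r$.*

Two special cases are the following.

* Take $A=\sqrt d\,P$ with $P$ a uniform Pauli operator. Then $C\varepsilon^{-2}rd\log d\log(ed/r)$ measurements give the rank-$r$ RIP.
* Take $A$ and $\mathcal E$ diagonal. This covers all bounded orthonormal systems. In particular, $C\varepsilon^{-2}r\log(er)\log(ed/r)$ independent Fourier or Hadamard rows give the RIP of order $r$.

Section 4.3 shows that both counts are optimal over a wide range of $r$, including their dependence on $\varepsilon$.

### Method and credit

The upper bounds follow from one inequality, Theorem 4. Its proof approximates a linear functional by mirror descent at successively finer scales, with a single potential paying for all scales. This device is due to Burstein, Iosevich and Krause [7, 8, 9]. For matrices, the descent is the matrix multiplicative weights method, used to learn quantum states in [1]. Tolerating a small set of badly approximated coordinates is an idea from [5, 11]. Replacing union bounds by relative entropy in a chaining argument is as in [3].

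The main new step is an exact telescoping expansion of the square. Once the record of the descent is fixed, each term of the expansion is *affine* in the unknown functional. It can therefore be bounded by a linear estimate and Gaussian concentration. The accuracy $\varepsilon$ never enters the chaining, which is why no factor $\log(1/\varepsilon)$ is lost.

The lower bound adapts the subspace obstruction of [4] to stabilizer states, and uses a change of measure to capture the dependence on $\varepsilon$.

## 2. An inequality for sums of squares

Let $V$ be a finite-dimensional real normed space. Let $F:V\to\mathbb R$ be differentiable, with $F(0)=0$ and
$$F(u+v)\le F(u)+F'(u)v+\tfrac12\|v\|_V^2\qquad(u,v\in V).\tag{1}$$
Let $T$ be a nonempty subset of the unit ball of $V^*$, and let $D\ge1$ satisfy
$$x(u)\le F(u)+D\qquad(x\in T,\ u\in V).\tag{2}$$

**Theorem 4.** *Let $a_1,\dots,a_N$ lie in the unit ball of $V$. Suppose that $0<\sigma\le1$ and $\frac1N\sum_ix(a_i)^2\le\sigma^2$ for all $x\in T$. Then, for independent uniform signs $\xi_i$,*
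$$\mathbb E\sup_{x\in T}\Big|\sum_{i=1}^N\xi_i\,x(a_i)^2\Big|\le C\sigma\sqrt{ND\log(e/\sigma)}.$$

**Proof.** Let $\nu$ be the uniform probability measure on $[N]=\{1,\dots,N\}$, and let $\|\cdot\|$ be the $L_2(\nu)$ norm. Let $\gamma_1,\dots,\gamma_N$ be independent standard Gaussians. Put
$$G(h)=N^{-1/2}\sum_i\gamma_ih(i),\qquad f_x(i)=x(a_i),$$
$$L=\log(e/\sigma),\qquad t_j=2^{-j},\qquad \eta_j=\sigma^2t_j^4.$$
Thus $|f_x|\le1$ and $\|f_x\|\le\sigma$. Since $\gamma_i$ has the same law as $\xi_i|\gamma_i|$, Jensen's inequality shows that it suffices to prove
$$\mathbb E\sup_{x\in T}|G(f_x^2)|\le C\sigma\sqrt{DL}.\tag{3}$$

**Step 0: a linear estimate.** For every fixed $h:[N]\to\mathbb R$,
$$\mathbb E\sup_{x\in T}G(hf_x)\le\sqrt{2D}\,\|h\|.\tag{4}$$
The argument is standard (compare [13]). Put $S=N^{-1/2}\sum_i\gamma_ih(i)a_i$, so that $G(hf_x)=x(S)$. For $\lambda>0$, (2) gives $\lambda\sup_xx(S)\le D+F(\lambda S)$. Applying (1) and integrating the $\gamma_i$ one at a time gives $\mathbb EF(\lambda S)\le\lambda^2\|h\|^2/2$. Optimizing over $\lambda$ proves (4).

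**Step 1: a randomized encoding.** Fix $x\in T$. The following procedure writes a sequence of letters from the alphabet $\{*\}\cup([N]\times\{\pm1\})$. It does not look at the $\gamma_i$.

Start with $u=0$. In stage $j=1,2,\dots$, repeatedly compute
$$B=\{i:\ |x(a_i)-F'(u)a_i|>t_j\}$$
and act as follows.

* If $\nu(B)>\eta_j$, choose $i$ uniformly from $B$ and let $s$ be the sign of $x(a_i)-F'(u)a_i$. Write the letter $(i,s)$ and replace $u$ by $u+st_ja_i$. Call this an *update*.
* If $\nu(B)\le\eta_j$, write $*$, set $B_j=B$, and pass to stage $j+1$, keeping the current $u$.

By (1), an update in stage $j$ increases $x(u)-F(u)$ by at least $t_j^2-t_j^2/2=t_j^2/2$. This quantity starts at $0$ and, by (2), never exceeds $D$. Hence every stage ends, and the numbers $m_j$ of updates in stage $j$ satisfy $\sum_jm_jt_j^2\le2D$. With $n_j=m_1+\dots+m_j$, every run therefore satisfies
$$\sum_{j\ge1}t_j^2n_j=\frac43\sum_{j\ge1}t_j^2m_j\le\frac83D.\tag{5}$$

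For $j\ge1$, let $W_j$ be the set of finite words that contain exactly $j$ stars and end with a star. Let $W_0$ consist of the empty word. For $w\in W_j$, let $w^-$ be its prefix in $W_{j-1}$.

Write $w_j\in W_j$ for the random output of the first $j$ stages, $q_{x,j}$ for its law, and $\mathbb E_x$ for expectation over the procedure. The law $q_{x,j}$ has finite support. For $w\in W_j$, put
$$T_w=\{x\in T:\ q_{x,j}(w)>0\}.$$

Give the star weight $1/2$ and every other letter weight $1/(4N)$. Let $\pi(w)$ be the product of the weights of the letters of $w$. On $W_j$, $\pi$ is a probability distribution: it is the law of independent letters stopped at the $j$-th star.

In the procedure, each update letter in the first $j$ stages has conditional probability at most $1/(\eta_jN)$. Consequently
$$\log\frac{q_{x,j}(w_j)}{\pi(w_j)}\le j\log2+n_j\log\frac4{\eta_j}\le j+3(L+j)n_j.\tag{6}$$

**Step 2: the telescoping expansion.** A word $w\in W_j$ determines the value $u_w$ of $u$ at the end of stage $j$, without reference to $x$. For $j\ge1$, let $h_w(i)$ be the point of $[-1,1]$ nearest to $F'(u_w)a_i$, and define
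$$g_w=h_w\mathbf 1_{\{|h_w|>2t_j\}},\qquad \varphi_w=g_w-g_{w^-},\qquad b_w=\big(\|\varphi_w\|^2+\sigma^2t_j^2\big)^{1/2}.$$
For the empty word put $g_w=0$. All these objects depend only on $w$. For $x\in T_w$, define
$$\Delta_{w,x}=(f_x-g_{w^-})^2-(f_x-g_w)^2=\varphi_w\,(2f_x-g_w-g_{w^-}).\tag{7}$$

Fix $j\ge1$, $w\in W_j$ and $x\in T_w$, and put $B_0=\varnothing$. Outside $B_j$ we have $|f_x-h_w|\le t_j$. So, outside $B_j$,
$$|f_x-g_w|\le3t_j,\qquad\text{and}\qquad g_w=0\ \text{ wherever }|f_x|\le t_j.\tag{8}$$
The same assertions hold trivially for $j=0$. Since $t_{j-1}=2t_j$, it follows that outside $B_j\cup B_{j-1}$,
$$|\varphi_w|\le9t_j\mathbf 1_{\{|f_x|>t_j\}},\qquad |\Delta_{w,x}|\le9t_j|\varphi_w|.$$
The set $B_j\cup B_{j-1}$ has measure at most $17\sigma^2t_j^4$, and everywhere $|\varphi_w|\le2$ and $|\Delta_{w,x}|\le4$. Therefore
$$\|\Delta_{w,x}\|^2\le81t_j^2\|\varphi_w\|^2+272\sigma^2t_j^4\le(17t_jb_w)^2,\tag{9}$$
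$$b_w^2\le81t_j^2\,\nu(|f_x|>t_j)+18\sigma^2t_j^2.\tag{10}$$

Pointwise, $\sum_jt_j^2\mathbf 1_{\{|f_x|>t_j\}}\le\frac43f_x^2$. Thus (10) shows that every run satisfies
$$\sum_{j\ge1}b_{w_j}^2\le114\sigma^2,\qquad b_{w_j}\le10t_j.$$
Let $J=\lceil\log_2(1/\sigma)\rceil$, so that $J\le2L$ and $t_J\le\sigma$. Use the first bound for $j\le J$, together with Cauchy–Schwarz, and the second bound for $j>J$. This gives
$$\sum_{j\ge1}b_{w_j}\le C\sigma\sqrt L,\qquad \sum_{j\ge1}(L+j)\,b_{w_j}^2\le C\sigma^2L.\tag{11}$$

Finally, $B_j$ is empty once $\eta_j<1/N$, so $g_{w_j}\to f_x$ by (8). Summing (7), we obtain for every run
$$f_x^2=\sum_{j\ge1}\Delta_{w_j,x}.\tag{12}$$

**Step 3: a single word.** Let $j\ge1$ and $w\in W_j$ with $T_w\neq\varnothing$, and put
$$Z_w=\sup_{x\in T_w}G(\Delta_{w,x}).$$
By (7), $\Delta_{w,x}$ equals $2\varphi_wf_x$ plus a function that does not depend on $x$. The latter contributes nothing to the mean of $Z_w$, so (4) gives
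$$\mathbb EZ_w\le2\sqrt{2D}\,\|\varphi_w\|\le3\sqrt D\,b_w.$$

By (9), $Z_w$ is a $17t_jb_w$-Lipschitz function of $(\gamma_i)$. Gaussian concentration [15] states that $\mathbb P(Z-\mathbb EZ>s)\le e^{-s^2/(2\ell^2)}$ for an $\ell$-Lipschitz function $Z$ of a standard Gaussian vector. Hence
$$Y_w=\frac{(Z_w-\mathbb EZ_w)_+}{34\,t_jb_w}$$
satisfies $\mathbb P(Y_w>y)\le e^{-2y^2}$ for $y>0$, and so $\mathbb Ee^{Y_w^2}\le2$. By construction,
$$G(\Delta_{w,x})\le3\sqrt D\,b_w+34\,t_jb_wY_w\qquad(x\in T_w).\tag{13}$$
If $T_w=\varnothing$, put $Y_w=0$.

**Step 4: all words at once.** Define
$$R_j=\log\sum_{w\in W_j}\pi(w)e^{Y_w^2}\ge0,\qquad R=\sum_{j\ge1}t_j^2(1+R_j).$$
These random variables do not depend on $x$. By Jensen's inequality $\mathbb ER_j\le\log2$, so $\mathbb ER\le1$.

Fix $(\gamma_i)$ with $R<\infty$, and let $x\in T$ be arbitrary. Another application of Jensen's inequality gives
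$$\mathbb E_x\Big[Y_{w_j}^2-\log\frac{q_{x,j}(w_j)}{\pi(w_j)}\Big]\le\log\mathbb E_x\Big[\frac{\pi(w_j)}{q_{x,j}(w_j)}e^{Y_{w_j}^2}\Big]\le R_j.$$
Combining this with (6) and (5), we get
$$\sum_{j\ge1}\frac{t_j^2}{L+j}\,\mathbb E_xY_{w_j}^2\le\sum_{j\ge1}t_j^2\big(R_j+1+3\,\mathbb E_xn_j\big)\le R+8D.\tag{14}$$

**Step 5: summation.** Apply $G$ to (12), use (13), and average over the procedure. By Cauchy–Schwarz, (11) and (14),
$$
\begin{aligned}
G(f_x^2)&\le3\sqrt D\;\mathbb E_x\sum_jb_{w_j}+34\Big(\mathbb E_x\sum_j(L+j)b_{w_j}^2\Big)^{1/2}\Big(\sum_j\frac{t_j^2}{L+j}\mathbb E_xY_{w_j}^2\Big)^{1/2}\\
&\le C\sigma\sqrt{L(D+R)}.
\end{aligned}
$$
The last expression is nonnegative and does not depend on $x$. Since $\mathbb ER\le1\le D$, we conclude that $\mathbb E\sup_xG(f_x^2)_+\le C\sigma\sqrt{DL}$. The same bound holds for the negative part by symmetry of $(\gamma_i)$. This proves (3). ∎

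## 3. Proofs of the upper bounds

Let $V$ be the space of complex $d\times d$ matrices with the operator norm, regarded as a real space. Put
$$\hat u=\begin{pmatrix}0&u\\u^\dagger&0\end{pmatrix},\qquad F(u)=\log\Big(\frac1{2d}\operatorname{Tr}e^{\hat u}\Big).$$
The eigenvalues of $\hat u$ are $\pm s_k(u)$, where the $s_k(u)$ are the singular values of $u$.

**Lemma 5.** *This $F$ satisfies (1). If $1\le r\le d$, $\|X\|_1\le1$ and $\|X\|_2^2\le1/r$, then $\operatorname{Re}\langle X,u\rangle\le F(u)+\log(8d/r)$ for all $u$.*

**Proof.** Let $\tau=e^{\hat u}/\operatorname{Tr}e^{\hat u}$, so that $F'(u)v=\operatorname{Tr}\tau\hat v$. The Golden–Thompson inequality, $\operatorname{Tr}e^{H+H'}\le\operatorname{Tr}e^He^{H'}$ for Hermitian $H,H'$, gives
$$F(u+v)-F(u)\le\log\operatorname{Tr}\tau e^{\hat v}\le\operatorname{Tr}\tau\hat v+\tfrac12\|v\|_\infty^2.$$
The last step is Hoeffding's lemma, $\log\mathbb Ee^\zeta\le\mathbb E\zeta+a^2/2$ for $|\zeta|\le a$, applied to the spectral distribution of $\hat v$ in the state $\tau$.

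Next, put $p_k=s_k(X)+(1-\|X\|_1)/d$. This is a probability vector, and $\sum_kp_k^2\le(r^{-1/2}+d^{-1/2})^2\le4/r$. Von Neumann's trace inequality and two applications of Jensen's inequality give
$$
\begin{aligned}
\operatorname{Re}\langle X,u\rangle\le\sum_kp_ks_k(u)&\le\log\sum_ke^{s_k(u)}+\sum_kp_k\log p_k\\
&\le F(u)+\log(2d)+\log\sum_kp_k^2 .
\end{aligned}
$$
This proves the lemma. ∎

**Proposition 6.** *Let $A_1,\dots,A_N$ be independent copies of a random $d\times d$ matrix $A$ with $\|A\|_\infty\le1$. Let $1\le r\le d$, $0<\sigma\le1$ and $\varepsilon,\delta\in(0,1)$. Let $\mathcal X$ be a set of matrices $X$ satisfying*
$$\|X\|_1\le1,\qquad \|X\|_2^2\le1/r,\qquad \mathbb E|\langle X,A\rangle|^2\le\sigma^2.$$
*If $N\ge C\varepsilon^{-2}\sigma^{-2}\big(\log(e/\sigma)\log(ed/r)+\log(1/\delta)\big)$, then with probability at least $1-\delta$,*
$$\Big|\frac1N\sum_i|\langle X,A_i\rangle|^2-\mathbb E|\langle X,A\rangle|^2\Big|\le\varepsilon\sigma^2\qquad\text{for all }X\in\mathcal X.$$

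**Proof.** By continuity we may assume that $\mathcal X$ is countable and nonempty. Let $T$ consist of the functionals $\operatorname{Re}\langle X,\cdot\rangle$ and $\operatorname{Re}\langle iX,\cdot\rangle$ for $X\in\mathcal X$. They have norm at most one, and by Lemma 5 they satisfy (2) with $D=\log(8d/r)$. Splitting into real and imaginary parts, the deviation to be bounded is at most $2Z$, where
$$Z=\sup_{x\in T}\Big|\frac1N\sum_ix(A_i)^2-\mathbb E\,x(A)^2\Big|.$$

Put $L=\log(e/\sigma)$ and $\hat\sigma^2=\min(1,\sigma^2+Z)$. Conditionally on the $A_i$, Theorem 4 applies with parameter $\hat\sigma$, and $\log(e/\hat\sigma)\le L$. By the standard symmetrization inequality,
$$\mathbb EZ\le\frac2N\,\mathbb E\sup_{x\in T}\Big|\sum_i\xi_ix(A_i)^2\Big|\le C\sqrt{\frac{DL}N}\;\mathbb E\hat\sigma\le C\sqrt{\frac{DL}N}\sqrt{\sigma^2+\mathbb EZ}.$$
Hence $\mathbb EZ\le C\big(\sigma\sqrt{DL/N}+DL/N\big)$.

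The functions $\pm(x(\cdot)^2-\mathbb E\,x(A)^2)$ are centered, are bounded by $1$ on the support of $A$, and have variance at most $\sigma^2$. For any countable class with these properties, Bousquet's form of Talagrand's inequality [6] states that, with probability at least $1-e^{-y}$,
$$Z\le\mathbb EZ+\sqrt{\frac{2y(\sigma^2+2\mathbb EZ)}N}+\frac y{3N}.$$
Taking $y=\log(1/\delta)$, we obtain with probability at least $1-\delta$
$$Z\le C\Big(\sigma\sqrt{\frac{DL+y}N}+\frac{DL+y}N\Big).$$
Under the hypothesis on $N$, this is at most $\varepsilon\sigma^2/2$. ∎

**Proof of Theorem 1.** Let $A$ have law $\mu$, and let $\mathcal X$ be the set of matrices $X=|\phi\rangle\langle\psi|$ with $\phi,\psi$ unit vectors. Isotropy gives $\mathbb E|\langle X,A\rangle|^2=1/d$, and
$$\frac1N\sum_i|\langle X,U_i\rangle|^2=\langle\phi|\,\Phi(|\psi\rangle\langle\psi|)\,|\phi\rangle.$$
Proposition 6 with $r=1$ and $\sigma^2=1/d$ gives $\|\Phi(\rho)-I/d\|_\infty\le\varepsilon/d$ for all pure states $\rho$, with probability at least $1-\delta$. Convexity extends this to all states. ∎

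**Proof of Theorem 3.** Apply Proposition 6 to $A/K$, with $\sigma^2=1/(K^2r)$ and
$$\mathcal X=\{X\in\mathcal E:\ \|X\|_2^2=1/r,\ \|X\|_1\le1\}.$$
The result follows by homogeneity. ∎

## 4. Proofs of the lower bounds

### 4.1. A change of measure

Let $\mu$ be a probability measure, and let $\mu_N$ be the empirical measure of $N$ independent samples. Let $(S_\alpha)$ be a finite family of events, all of measure $p\in(0,1/120]$. For $0<\varepsilon<1$, let $\mathcal G$ be the event
$$|\mu_N(S_\alpha)-p|\le\varepsilon p\quad\text{for all }\alpha.$$
With $\alpha,\beta$ independent and uniform, put
$$M(\kappa)=\mathbb E_{\alpha,\beta}\exp\big(\kappa\,\mu(S_\alpha\cap S_\beta)/p\big).$$

**Lemma 7.**

*(a) If $1\le\kappa\le1/(2p^2)$ and $N\le\kappa/(16p\varepsilon^2)$, then $\mathbb P(\mathcal G)\le40/\sqrt\kappa+\sqrt{M(\kappa)-1}$.*

*(b) For every $N$, $\mathbb P(\mathcal G^c)\ge c\exp(-16\varepsilon^2pN)$.*

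**Proof.** On $\mathcal G$ we have $0<\mu_N(S_\alpha)\le2p$. So $\mathcal G$ is empty unless $Np\ge1/2$, which we now assume.

For (b), set $\kappa=\max(6400,\,16\varepsilon^2pN)$. In both cases put $\theta=\sqrt{\kappa/(Np)}$, so that $4\varepsilon\le\theta\le\sqrt{2\kappa}$. Also $\theta p\le1$: in (a) this follows from the hypothesis on $\kappa$, and in (b) from $\theta\le120$.

Thus $1+\theta(\mathbf 1_{S_\alpha}-p)$ is a probability density with respect to $\mu$. It gives $S_\alpha$ a mass between $p(1+\theta/2)$ and $p(1+\theta)$. Let $\Lambda_\alpha$ be the corresponding product density of $N$ samples. Under this law, $\mathcal G$ forces $\mu_N(S_\alpha)$ to lie at least $\theta p/4$ below its mean. By Chebyshev's inequality,
$$\mathbb E[\Lambda_\alpha\mathbf 1_{\mathcal G}]\le\frac{16(1+\theta)}{\theta^2pN}\le\frac{40}{\sqrt\kappa}.\tag{15}$$
Moreover,
$$\mathbb E[\Lambda_\alpha\Lambda_\beta]=\big(1+\theta^2(\mu(S_\alpha\cap S_\beta)-p^2)\big)^N\le\exp\big(\kappa\,\mu(S_\alpha\cap S_\beta)/p\big).\tag{16}$$

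Let $\Lambda$ be the average of the $\Lambda_\alpha$. Then $\mathbb E\Lambda=1$ and $\mathbb E\Lambda^2\le M(\kappa)$. Since $\mathbb P(\mathcal G)\le\mathbb E[\Lambda\mathbf 1_{\mathcal G}]+\mathbb E|\Lambda-1|$, part (a) follows.

In (b), the right side of (15) is at most $1/2$. By Cauchy–Schwarz and (16),
$$\tfrac14\le\big(\mathbb E[\Lambda_\alpha\mathbf 1_{\mathcal G^c}]\big)^2\le e^\kappa\,\mathbb P(\mathcal G^c).$$
This proves (b). ∎

### 4.2. Proof of Theorem 2

**Stabilizer states.** Let $m=2^n$. Up to phases, the Pauli operators on $\mathbb C^m$ are
$$P_{a,b}|z\rangle=(-1)^{b\cdot z}|z+a\rangle,\qquad a,b,z\in\mathbb F_2^n.$$
The operators $P_{a,b}$ and $P_{a',b'}$ commute exactly when $a\cdot b'=a'\cdot b$.

For a symmetric $n\times n$ matrix $B$ over $\mathbb F_2$, the $m$ operators in
$$\mathcal L_B=\{P_{a,Ba}:a\in\mathbb F_2^n\}$$
therefore commute, and have a common unit eigenvector $\psi_B$. By Parseval's identity, the sum of $|\langle\psi_B|P|\psi_B\rangle|^2$ over all Pauli operators $P$ is $m$. The members of $\mathcal L_B$ already contribute $m$, so
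$$|\langle\psi_B|P|\psi_B\rangle|^2=\mathbf 1_{\{P\in\mathcal L_B\}}.\tag{17}$$

We have $|\mathcal L_B\cap\mathcal L_{B'}|=2^{\dim\ker(B-B')}$. There are at most $4\cdot2^{k(n-k)}$ subspaces of dimension $k$ in $\mathbb F_2^n$. A uniform symmetric matrix vanishes on a given one with probability $2^{-k(n-k)-k(k+1)/2}$. Taking $k=\lceil n/2\rceil$, we find for independent uniform $B,B'$ that
$$\mathbb P\big(\dim\ker(B-B')\ge n/2\big)\le4\cdot2^{-n^2/8}.$$
With $\kappa=n^2/16$, this gives
$$\mathbb E_{B,B'}\exp\big(\kappa|\mathcal L_B\cap\mathcal L_{B'}|/m\big)\le\exp(\kappa2^{-n/2})+4(e/4)^\kappa\le1+Ce^{-cn}.\tag{18}$$

**The measure.** If $d$ is a power of two, take $m=d$, let $\mu$ be the Pauli measure, and put $S_B=\mathcal L_B$.

Otherwise choose $m=2^n$ with $d/4<m\le d/2$. Write $\mathbb C^d=E\oplus E^\perp$ with $E=\mathbb C^m$, and let $\Pi$ be the projection onto $E$. Fix a unitary $Q$ with $QE\subset E^\perp$. Let $W=P\oplus H$, where $P$ is a uniform Pauli operator on $E$ and $H$ is an independent Haar unitary on $E^\perp$. Let $W'$ be an independent copy of $W$. Define $\mu$ as the mixture of the law of $W$, with weight $m/d$, and the law of $WQW'$, with weight $1-m/d$.

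To check isotropy, note that
$$\Psi(X):=\mathbb E\,WXW^\dagger=\operatorname{Tr}(\Pi X)\frac\Pi m+\operatorname{Tr}\big((I-\Pi)X\big)\frac{I-\Pi}{d-m}$$
is a trace-preserving projection onto the span of $\Pi$ and $I$. The channel associated with $\mu$ is
$$\Theta(X)=\frac md\Psi(X)+\Big(1-\frac md\Big)\Psi\big(Q\Psi(X)Q^\dagger\big).$$
It satisfies $\Theta=\Theta\circ\Psi$, $\Theta(I)=I$ and $\Theta(\Pi/m)=I/d$. Hence $\Theta(X)=(\operatorname{Tr}X)I/d$ for all $X$. In this case let $S_B$ be the set of unitaries $P\oplus H$ with $P\in\mathcal L_B$.

**Conclusion.** In both cases,
$$\mu(S_B)=p:=1/d,\qquad \mu(S_B\cap S_{B'})/p=|\mathcal L_B\cap\mathcal L_{B'}|/m.$$
By (17), and because $WQW'$ maps $E$ into $E^\perp$, we have almost surely
$$\langle\psi_B|\,\Phi(|\psi_B\rangle\langle\psi_B|)\,|\psi_B\rangle=\mu_N(S_B).$$
So if $\Phi$ is $\varepsilon$-randomizing, then $\mathcal G$ holds.

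For large $d$, Lemma 7(a) applies with $\kappa=n^2/16$. Together with (18), it gives $\mathbb P(\mathcal G)\le C/n$ whenever $N\le dn^2/(256\varepsilon^2)$. Since $n\ge\log_2d-2$, this proves (a). Part (b) is Lemma 7(b).

If the success probability is at least $1-\delta\ge1/2$, then (a) gives $\varepsilon^2N/d\ge c\log^2d$, and (b) gives $16\varepsilon^2N/d\ge\log(1/\delta)-C$. Together these imply the last assertion of the theorem. ∎

### 4.3. Sharpness of Theorem 3

**Proposition 8.** *Let $d=2^\ell$ be sufficiently large, let $r=2^k\le\sqrt d$, and let $0<\varepsilon<1$. Suppose that the inequality in Theorem 3 holds simultaneously for all $X\in\mathcal E$ of rank at most $r$, with probability at least $1/2$.*

*(a) For Pauli measurements, $N\ge c\varepsilon^{-2}rd\log^2d$.*

*(b) For Walsh–Hadamard rows, if $r\ge\ell^5$, then $N\ge c\varepsilon^{-2}r\log r\log d$.*

**Proof.** (a) Put $m=d/r=2^n$, so that $n\ge\ell/2$. Let $X_B=r^{-1/2}|\psi_B\rangle\langle\psi_B|\otimes I_r$, which has rank $r$ and $\|X_B\|_2=1$. By (17),
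$$|\langle X_B,\sqrt d\,P\rangle|^2=rd\,\mathbf 1_{\{P\in\mathcal L_B\otimes I_r\}}.$$
The RIP therefore implies $\mathcal G$ for the events $\mathcal L_B\otimes I_r$, which have measure $p=1/(rd)$. Apply Lemma 7(a) and (18), with $\kappa=n^2/16$.

(b) Here $A=\operatorname{diag}\big((-1)^{z\cdot v}\big)_{v\in\mathbb F_2^\ell}$ with $z$ uniform in $\mathbb F_2^\ell$. For a $k$-dimensional subspace $H$, put $X_H=r^{-1/2}\operatorname{diag}(\mathbf 1_H)$. Then $|\langle X_H,A\rangle|^2=r\mathbf 1_{\{z\in H^\perp\}}$. So the RIP implies $\mathcal G$ for the events $S_H=H^\perp$. These satisfy $p=1/r$ and $\mu(S_H\cap S_{H'})/p=|H\cap H'|/r$.

Let $j=\lceil k/2\rceil$. A uniform $H'$ contains a given $j$-dimensional subspace with probability at most $2^{-j(\ell-k)}$. Since $k\le\ell/2$,
$$\mathbb P\big(\dim(H\cap H')\ge j\big)\le4\cdot2^{j(k-j)-j(\ell-k)}\le4\cdot2^{-k\ell/8}.$$
With $\kappa=k\ell/16$, we get $M(\kappa)\le\exp(\kappa/\sqrt r)+4(e/4)^\kappa$. This tends to $1$ as $\ell\to\infty$, because $r\ge\ell^5$. Lemma 7(a) finishes the proof. ∎
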